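\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\emp}{emp}

\begin{document}

\title{Hierarchical Structure up to the Heisenberg Time in Quantum Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keating has argued, using the diagonal approximation, that periodic orbits contribute to the trace formula like a branching random walk. He conjectured that chaotic spectral determinants therefore have log-correlated extremes and converge to Gaussian multiplicative chaos. We prove these statements for randomly wired directed quantum graphs. The branching structure holds with bounded total error from the shortest orbits to the Heisenberg time. For a graph with $N$ bonds, the maximum of the logarithm of the determinant is $\log N-(\frac34+o(1))\log\log N$. Both results include graphs of any fixed degree $d\ge2$. When the degree grows, however slowly, the moments obey the Keating--Snaith formula and the determinant converges to Gaussian multiplicative chaos throughout the subcritical phase.
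\end{abstract}

\maketitle

\section{Introduction}

Gutzwiller's trace formula \cite{Gutz} expresses the logarithm of a spectral determinant as a sum over classical periodic orbits. Since Berry's work on spectral rigidity \cite{Berry}, statistical information has usually been extracted from it by the diagonal approximation, which treats the phases of different orbits as independent. The difficulty is that individual energy levels are resolved only by orbits as long as the Heisenberg time, where this approximation is uncontrolled.

Keating \cite{Keating} used the diagonal approximation to identify a tree-like structure in the orbit sum. Each dyadic range of periods contributes a Gaussian of variance $\frac12\log2$. At two nearby energies these contributions agree up to a branching scale and are independent beyond it. He was led to conjecture that spectral determinants converge to Gaussian multiplicative chaos and share the extreme value statistics of the branching random walk.

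For Haar-distributed unitary matrices (the CUE), the analogous predictions of Fyodorov, Hiary and Keating \cite{FHK} have been confirmed \cite{ABB,PZ,CMN}, as has convergence to multiplicative chaos \cite{Webb,NSW}. The leading order of the maximum is also known for Wigner matrices \cite{BLZ}. The subject is surveyed in \cite{BK}. For quantised chaotic systems, the rigorous results I know of concern smoothed counting functions and much shorter orbits. Rudnick \cite{Rudnick} treats random hyperbolic surfaces, taking the genus to infinity before the period. Moy \cite{Moy} obtains Gaussian fluctuations for randomly perturbed Schr\"odinger operators, with periods up to $c|\log\hbar|$. Maltsev and Osman \cite{MO} compute the variance for two ensembles of undirected quantum graphs, with periods up to a fractional power of the Heisenberg time.

In this paper I prove the branching structure, and both of Keating's conjectures, for the unsmoothed spectral determinants of a class of directed quantum graphs. The method is to attach the bonds one at a time and follow the scattering matrix of the unfinished graph. The recursion involved is the Liv\v sic map studied by Neretin \cite{Neretin}. For Haar matrices it leads to the factorisation of the characteristic polynomial into independent variables \cite{BHNY}. Here the recursion starts from a deterministic, possibly sparse, matrix and the factors are dependent. The new observation is that they are governed by two scalar quantities, which obey the same Riccati equation up to small errors.

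\section{Spectral determinants and trace formulae on graphs}\label{sec:det}

Let $W=W_N$ be an $N\times N$ unitary matrix, describing a scatterer with $N$ entrances (columns) and $N$ exits (rows). Take $N$ directed bonds with rationally independent lengths $L_j\in[1,2]$, and put $L={\rm diag}(L_j)$. A {\em wiring} is a pair of permutations $(\sigma,\pi)$: bond $j$ runs from exit $\sigma(j)$ to entrance $\pi(j)$. We choose the wiring uniformly at random. If $W$ is block diagonal with $d\times d$ blocks, the blocks are vertices and we obtain the configuration model of a $d$-regular directed graph.

Set $S_{ij}=W_{\sigma(i)\pi(j)}$. The Hamiltonian is $-\ii\,\dd/\dd s$ on the bonds, with the self-adjoint boundary conditions $f_i(0)=\sum_jS_{ij}f_j(L_j)$ \cite{Carlson}. Its energy levels are the zeros of
\[
\Delta(E)=\det(I-\e^{\ii EL}S).
\]
The Heisenberg time is $\sum_jL_j\asymp N$. For ${\rm Im}\,E>0$ the trace formula is exact \cite{KS}:
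\begin{equation}\label{trace}
\log\Delta(E)=-\sum_{t\ge1}\frac1t\Tr(\e^{\ii EL}S)^t=\sum_pA_p\e^{\ii EL_p},
\end{equation}
where $p$ runs over periodic orbits of length $L_p$.

For an $m\times m$ unitary matrix $A$, let $\rho(A)=m^{-1}\sum_{r,s}|A_{rs}|^4$. This is the probability that two independent classical particles sent into the same random entrance leave by the same exit. Our only chaos assumption, in force throughout, is
\begin{equation}\label{chaos}
\rho(W)\le1-\eta\qquad\text{for a fixed }\eta>0.
\end{equation}
Fourier matrices at vertices of degree $d$ give $\rho(W)=1/d$.

We group the orbits as follows. Let $\Delta_m$ be the principal minor of $I-\e^{\ii EL}S$ on the indices $m+1,\dots,N$, so that $\Delta_N=1$ and $\Delta_0=\Delta$. Put
\[
m_k=\lfloor2^{-k}N\rfloor,\qquad n=\lfloor\log_2N\rfloor+1,\qquad Y_k=\log\Delta_{m_{k+1}}-\log\Delta_{m_k}.
\]
Then $\log\Delta=\sum_{k=0}^{n-1}Y_k$ exactly. We call $(m_{k+1},m_k]$ the $k$th {\em generation}. The term $Y_k$ is the part of \eqref{trace} coming from orbits whose lowest bond label is in this generation. An orbit through $t$ distinct bonds typically has lowest label of order $N/t$, so this is a smoothed form of the dyadic splitting in \cite{Keating}.

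If $E$ is uniform on $[0,T]$ and $T\to\infty$, then by the Kronecker--Weyl theorem (cf.~\cite{BG}) the function $x\mapsto\Delta(E+x)$ converges in distribution to
\[
\det(I-D\e^{\ii xL}S),\qquad D={\rm diag}(d_j),
\]
where the $d_j$ are independent uniform phases. From now on $\Delta(x)$, $\Delta_m(x)$ and $Y_k(x)$ refer to this limit. We write $\langle\cdot\rangle$ for the energy average at fixed wiring, and $\E$, $\PP$ when the wiring is averaged too. A limit holds {\em for typical wirings} if it holds in probability over the wiring.

Given $x_1,\dots,x_\ell\in[0,1]$, write $i\sim_kj$ if $x_i$ and $x_j$ are linked by a chain of these points with steps at most $2^{-k}$.

\begin{theorem}\label{thm:tree}
On an enlarged probability space there are centred circular complex Gaussian vectors $(X_k(x_i))_{i\le\ell}$, independent for different $k$, with $\E X_k(x_i)\overline{X_k(x_j)}=\one_{i\sim_kj}\log2$, such that
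\[
\E\exp\Big(\frac1{8\ell}\sum_{k=0}^{n-1}\sum_{i=1}^\ell|Y_k(x_i)-X_k(x_i)|\Big)\le C(\ell,\eta).
\]
\end{theorem}

The real parts of the $X_k$ have variance $\frac12\log2$. At two energies $x,y$ they coincide for $k\le\log_2|x-y|^{-1}$ and are independent afterwards. This is the tree of \cite{Keating}, and the error summed over all its levels stays bounded.

\begin{theorem}\label{thm:max}
In probability as $N\to\infty$,
\[
\max_{0\le x\le1}\log|\Delta(x)|=\log N-\Big(\frac34+o(1)\Big)\log\log N.
\]
\end{theorem}

Let $c(\gamma)=\mathsf G(1+\gamma/2)^2/\mathsf G(1+\gamma)$, where $\mathsf G$ is the Barnes function.

\begin{theorem}\label{thm:gmc}
For every $\gamma\ge0$ we have $\E|\Delta|^\gamma\asymp N^{\gamma^2/4}$. If $\rho(W)\to0$, the following hold for typical wirings.
\begin{enumerate}
\item[(a)] $\langle|\Delta|^\gamma\rangle\sim c(\gamma)N^{\gamma^2/4}$ for every $\gamma\ge0$.
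\item[(b)] Let the lengths be the first $N$ terms of a sequence for which $\Lambda(x)=\lim N^{-1}\sum_{j\le N}\e^{\ii xL_j}$ exists. For $0<\gamma<2$, the measure $|\Delta(x)|^\gamma\dd x/\langle|\Delta|^\gamma\rangle$ on $[0,1]$ converges in distribution, under the energy average, to the Gaussian multiplicative chaos with parameter $\gamma$ and covariance $-\frac12\log|1-\Lambda(x-y)|$.
\end{enumerate}
\end{theorem}

\section{Hierarchical organisation of the orbits}\label{sec:tree}

\subsection*{Attaching the bonds}

We attach the bonds in the order $m=N,\dots,1$. Let $\F_m$ be generated by $\sigma(j),\pi(j),d_j$ for $j>m$, and let $\E_m$ be the corresponding conditional expectation. Given $\F_m$, the exit $\alpha=\sigma(m)$, the entrance $\beta=\pi(m)$ and the phase $d_m$ are independent, and $\alpha,\beta$ are uniform among the $m$ unused channels.

Starting from $\Sigma_N(x)=W$, put $z=z_m(x)=d_m\e^{\ii xL_m}$ and $a=a_m(x)=\Sigma_m(x)_{\alpha\beta}$, and define
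\begin{equation}\label{step}
(\Sigma_{m-1})_{rs}=(\Sigma_m)_{rs}+\frac z{1-za}(\Sigma_m)_{r\beta}(\Sigma_m)_{\alpha s},\qquad r\ne\alpha,\ s\ne\beta.
\end{equation}
The matrix $\Sigma_m$ is $\F_m$-measurable. It is unitary, because \eqref{step} feeds the output at $\alpha$ into $\beta$ without changing its modulus. The added term has rank at most one and norm $(1-|a|^2)/|1-za|\le2$.

Equation \eqref{step} is also Gaussian elimination in $I-D\e^{\ii xL}S$. The Schur complement of the block $(m,N]$ is $I-U^{[m]}$, where $U^{[m]}_{ij}=z_i(\Sigma_m)_{\sigma(i)\pi(j)}$. Hence
\begin{equation}\label{mart}
Y_k(x)=\sum_{m_{k+1}<m\le m_k}\log\big(1-z_m(x)a_m(x)\big).
\end{equation}
The branches agree because both sides are holomorphic for $|d_j|<1$ and vanish at $D=0$. Each term has zero average over $d_m$.

The two quantities we follow are
\[
\rho_m(x)=\rho(\Sigma_m(x))\in[1/m,1],\qquad\tau_m(x,y)=\frac1m\Tr\Sigma_m(x)\Sigma_m(y)^*.
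\]
They enter through the identities
\begin{equation}\label{mom}
\E_m|a|^2=\frac1m,\qquad\E_m|a|^4=\frac{\rho_m}m,\qquad\E_m\,a_m(x)\overline{a_m(y)}=\frac{\tau_m(x,y)}m.
\end{equation}
In particular $\E_m|a|^3\le\sqrt{\rho_m}/m$. We write $w_m=w_m(x,y)=\e^{\ii(x-y)L_m}$.

To study large values we need tilted measures. Fix points $x_1,\dots,x_\ell\in[0,1]$ and bounded exponents $\gamma_{ik}\ge0$. For $m$ in generation $k$ let
\[
\phi_m=\prod_i|1-z_m(x_i)a_m(x_i)|^{\gamma_{ik}}.
\]
For a prescribed set of $m\ge8\ell$ we may also {\em truncate} $\phi_m$, multiplying it by the indicator that all $|a_m(x_i)|\le\frac12$. Jensen's inequality in $d_m$ and \eqref{mom} give $\E_m\phi_m\ge\frac12$. Taylor expansion gives
\begin{equation}\label{norm}
\E_m\phi_m=1+\frac1{4m}\sum_{i,j}\gamma_{ik}\gamma_{jk}(w_m\tau_m)(x_i,x_j)+O\Big(\frac1m\sum_i\sqrt{\rho_m(x_i)}\Big).
\end{equation}
Define $\dd\Q=\prod_m(\phi_m/\E_m\phi_m)\,\dd\PP$. The conditional density of step $m$ is bounded and equals
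\begin{equation}\label{dens}
1-\sum_i\gamma_{ik}\re\,z_m(x_i)a_m(x_i)+O\Big(\frac1m+\sum_i|a_m(x_i)|^2\Big).
\end{equation}
It therefore differs from $1$ by $O(m^{-1/2})$ in conditional $L^2$ norm.

Below, $\|\cdot\|_q$ is the norm in $L^q(\Q)$, with $q\ge2$ arbitrary. Constants may depend on $q$, $\ell$, $\eta$ and the bound on the exponents, but not on $N$ or the points.

\subsection*{The Riccati equation}

\begin{lemma}\label{lem:rec}
{\rm(i)} Suppose $e_{m-1}=\lambda_me_m+\xi_m+b_m$ for $j<m\le M$, where $\lambda_m$ is $\F_m$-measurable, $|\lambda_m|\le1+C/M$, and the $\xi_m$ are martingale differences. Then, with sums and maximum over $j<m\le M$,
\[
\|e_j\|_q\lesssim\|e_M\|_q+\Big\|\sum\E^\Q_m|\xi_m|^2\Big\|_{q/2}^{1/2}+\big\|\max|\xi_m|\big\|_q+\sum\|b_m\|_q.
\]
{\rm(ii)} Let $t_m$ be adapted, with $|t_m|\le1$. Suppose that $(m-1)t_{m-1}-mt_m$ is bounded and has conditional mean $-2t_m+w_mt_m^2+O(m^{-1/2})$, where the $w_m$ are deterministic phases. Let $R_{m-1}=R_m-w_m$ be deterministic, with $|R_m|\ge\max(m,cM)$ for $1\le m\le M$. Then
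\[
\|t_m-m/R_m\|_q\lesssim\|t_M-M/R_M\|_q+m^{-1/2}.
\]
\end{lemma}

\begin{proof}
(i) Divide $e_m$ by powers of $1+C/M$ and multiply it by predictable phases. This reduces us to $0\le\lambda_m\le1$. The coefficient of $\xi_m$ in $e_j$ is then monotone in $m$ and lies in $[0,1]$. By summation by parts, the $\xi_m$ contribute at most twice their largest partial sum. The Burkholder--Rosenthal inequality \cite[Theorem 21.1]{Burk} bounds the $L^q$ norm of that maximum by a constant times the two middle terms.

(ii) Direct calculation shows that $\bar t_m=m/R_m$ satisfies
\begin{equation}\label{det}
(m-1)\bar t_{m-1}-m\bar t_m=-2\bar t_m+w_m\bar t_m^2+(1-w_m\bar t_m)^2/R_{m-1}.
\end{equation}
Apply (i) to $e_m=t_m-\bar t_m$. Here $\lambda_m=(m-2+w_m(t_m+\bar t_m))/(m-1)$ has modulus at most $1+2/|R_m|$, while $\xi_m=O(1/m)$ and $b_m=O(m^{-3/2})$.
\end{proof}

For $\delta=|x-y|\le1$, put $R_m=N-\sum_{j>m}w_j$ and $h=\max(1,N\delta)$. We have $\re R_m\ge m$, $|{\rm Im}\,R_m|\gtrsim(N-m)\delta$ and $|1-w_j|\le2\delta$. So for $m\ge1$,
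\begin{equation}\label{R}
|R_m|\ge\max(m,ch),\qquad|R_m-m|\le2N\delta,\qquad|R_m-w_mm|\le2N\delta.
\end{equation}

\begin{proposition}\label{prop:ric}
There are numbers $0\le\bar\rho_m\lesssim\rho(W)m/N$ such that, under every $\Q$,
\[
\|\rho_m(x)-\bar\rho_m\|_q+\|\tau_m(x,y)-m/R_m\|_q\lesssim m^{-1/2}.
\]
\end{proposition}

\begin{proof}
{\em The estimate for $\rho_m$.} Write $A=\Sigma_m(x)$, and let $\zeta_{rs}$ be the added term in \eqref{step}. Then
\[
|A_{rs}+\zeta_{rs}|^4=|A_{rs}|^4+|\zeta_{rs}|^4+4|A_{rs}|^2\re\,\overline{A_{rs}}\zeta_{rs}+O(|A_{rs}||\zeta_{rs}|^2).
\]
The last three terms have bounded sums over $r,s$. For the term linear in $\zeta$, this is because the doubly stochastic matrix $(|A_{rs}|^2)$ has norm one. Thus $m\rho_m$ has bounded increments. In computing their mean up to $O(m^{-1/2})$, we may therefore ignore both the tilt and the event $|a|>\frac12$.

Deleting row $\alpha$ and column $\beta$ contributes $-2\rho_m+O(1/m)$. The linear term has zero average over $d_m$. The error term contributes $O(m^{-2}\sum|A_{rs}|)=O(m^{-1/2})$. Finally,
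\[
\sum|\zeta_{rs}|^4=\sum_r|A_{r\beta}|^4\sum_s|A_{\alpha s}|^4+O(|a|)
\]
has mean $\rho_m^2+O(m^{-1/2})$, since $\alpha$ and $\beta$ are independent. Lemma \ref{lem:rec}(ii) now applies with $M=N$, phases $1$, and denominators $m+N(1/\rho(W)-1)$, which are at least $\eta N$ by \eqref{chaos}. This proves the first estimate. In particular $\sum_m\|\rho_m\|_q/m\lesssim1$.

{\em One step for $\tau_m$.} Let $B=\Sigma_m(y)$, $T_m=m\tau_m$, $w=w_m$, $b=B_{\alpha\beta}$ and $z'=z_m(y)$. Put
\begin{gather*}
u=(B^*A)_{\beta\beta},\quad v=(AB^*)_{\alpha\alpha},\quad f=(AB^*A)_{\alpha\beta},\quad f'=(BA^*B)_{\alpha\beta},\\
\theta=z/(1-za),\quad\theta'=z'/(1-z'b),\quad\Xi=\|A-B\|_{\rm HS}^2=2\re(m-T_m).
\end{gather*}
The increments of $T_m$ are bounded, by the rank and norm bounds following \eqref{step}. Expanding that formula gives
\begin{align*}
T_{m-1}-T_m={}&-u-v+a\bar b+\theta\overline{\theta'}(u-a\bar b)(v-a\bar b)\\
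&+\theta[f-a(u+v-a\bar b)]+\overline{\theta'}[\overline{f'}-\bar b(u+v-a\bar b)].
\end{align*}
Write this as $-u-v+wuv+\kappa$. The variables $u,v$ are conditionally independent with mean $\tau_m$.

Consider the event $|a|,|b|\le\frac12$. Its complement has conditional probability $O(\omega)$, where $\omega=(\rho_m(x)+\rho_m(y))/m$. On this event the averages of $\theta$ and $\theta\overline{\theta'}$ over $d_m$ are $0$ and $w/(1-wa\bar b)$. The average of $\kappa$ is therefore
\begin{equation}\label{kmean}
a\bar b(1-wu)(1-wv)/(1-wa\bar b).
\end{equation}
On the same event,
\begin{equation}\label{ksize}
|\kappa|\lesssim|a-b|+|f-a|+|f'-b|+|a|\big(|1-u|+|1-v|+|1-w|\big).
\end{equation}
To see this, replace $b,f,f'$ by $a$, at the cost of the first three terms. What remains is a smooth function of $a,u,v,z,z'$. It vanishes when $a=0$. It also vanishes when $u=v=w=1$, because $|\theta|^2(1-|a|^2)=1+2\re\,\theta a$.

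By unitarity, $a-b$, $f-a$ and $f'-b$ each have conditional mean square $\Xi/m^2$. Also $\E_m|1-u|^2\le\Xi/m$ and $\E_m|a|^2|1-u|^2\le\Xi/m^2$, and likewise with $v$ for $u$ or $b$ for $a$. Note that
\[
T_{m-1}-T_m+1=(1-u)(1-v)-(1-w)uv+\kappa.
\]
Put $\chi=(1+\Xi)/m+\delta$. By \eqref{ksize}, this expression has conditional mean square $O(\chi^2)$ on our event. By \eqref{kmean}, $\kappa$ has conditional mean $O(\chi/m)$ there. Using \eqref{dens} and Cauchy--Schwarz for the tilt, we obtain
\begin{equation}\label{one}
\begin{split}
\E_m^\Q(T_{m-1}-T_m)&=-2\tau_m+w\tau_m^2+O(\chi m^{-1/2}+\omega),\\
{\rm Var}^\Q_m\,T_{m-1}&\lesssim\chi^2+\omega.
\end{split}
\end{equation}
Since $\chi\lesssim1$ and $\omega\le2/m$, the process $\tau_m$ satisfies the hypothesis of Lemma \ref{lem:rec}(ii).

{\em Iteration.} Let $M=\min(N,\lceil C_1h\rceil)$, with $C_1$ large, and let $e_m=T_m-m^2/R_m$. By \eqref{R} and Lemma \ref{lem:rec}(ii), it suffices to prove $\|e_M\|_q\lesssim\sqrt M$. As $e_N=0$, we may assume $M<N$.

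By \eqref{det} and \eqref{one}, Lemma \ref{lem:rec}(i) applies to $e_m$, starting from $N$, with
\[
\lambda_m=1-\frac2m+\frac wm\Big(\tau_m+\frac m{R_m}\Big),\qquad|\lambda_m|\le1.
\]
By \eqref{R}, we have $\chi\lesssim(h+|e_m|)/m$, and the last term of \eqref{det} is $O(h^2/m^3)$. The norms $\|\omega\|_q$ have bounded sum. So $e^*=\max_{m\ge M}\|e_m\|_q$ satisfies
\[
e^*\le C+C(h+e^*)M^{-1/2},
\]
with $C$ independent of $C_1$. For large $C_1$ this gives $e^*\lesssim\sqrt h$.
\end{proof}

\subsection*{Comparison with the branching random walk}

We say that $Z$ {\em has bounded exponential moments} if $\E^\Q\e^{\lambda|Z|}\le C_\lambda$ for every $\lambda$. We use the following criterion:
\begin{equation}\label{crit}
\parbox{0.8\textwidth}{if $0\le\zeta_k\le C$ and $\|\zeta_k\|_q\lesssim m_k^{-c}$ for all $q$, then $\sum_{k<n}\zeta_k$ has bounded exponential moments.}
\end{equation}
Indeed, let $J$ be the largest $n-k$ with $\zeta_k>m_k^{-c/2}$, or $0$ if there is none. Then $\Q(J\ge j)\lesssim2^{-cqj/2}$ for every $q$, and $\sum\zeta_k\lesssim1+J$.

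For $m$ in generation $k$ set
\[
\varepsilon_m=\sum_i\sqrt{\rho_m(x_i)}+\sum_{i,j}\big|(w_m\tau_m)(x_i,x_j)-\one_{i\sim_kj}\big|.
\]
Proposition \ref{prop:ric} and \eqref{R} give
\begin{equation}\label{eps}
\varepsilon_m\lesssim2^{-k/2}+\sum_{i\ne j}\min\Big(2^k|x_i-x_j|,\frac1{2^k|x_i-x_j|}\Big)+\varepsilon_m',
\end{equation}
where $\varepsilon_m'$ is bounded and $\|\varepsilon'_m\|_q\lesssim m^{-1/4}$. Every positive power of the deterministic part has bounded sum over $k$. By \eqref{crit}, $\sum\varepsilon_m/m$ has bounded exponential moments.

The sum of $1/m$ over generation $k$ is $\log2+O(1/m_k)$, so \eqref{norm} yields
\begin{equation}\label{change}
\prod_m\phi_m\,\dd\PP=2^{\frac14\sum_k\sum_{i\sim_kj}\gamma_{ik}\gamma_{jk}}\,\e^{\mathcal E}\dd\Q,\qquad|\mathcal E|\lesssim\sum\frac{\varepsilon_m}m,
\end{equation}
where the last sum is over the tilted generations. In particular,
\begin{equation}\label{moments}
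\E\prod_{i,k}\e^{\gamma_{ik}\re Y_k(x_i)}\asymp2^{\frac14\sum_k\sum_{i\sim_kj}\gamma_{ik}\gamma_{jk}}.
\end{equation}
This contains the first assertion of Theorem \ref{thm:gmc}.

Let $\tilde Y_k(x)$ be the sum \eqref{mart} restricted to the terms with $|a_m(x)|\le\frac12$.

\begin{proposition}\label{prop:couple}
Under every $\Q$, Gaussian vectors $X_k$ with the covariances in Theorem \ref{thm:tree} can be constructed so that $X_k$ is independent of $(\F_{m_k},X_0,\dots,X_{k-1})$, and
\[
\sum_{k,i}\Big|\tilde Y_k(x_i)-X_k(x_i)-\frac{\log2}2\sum_{j\sim_ki}\gamma_{jk}\Big|
\]
has bounded exponential moments. Moreover, for each $i$,
\[
\E^\Q\exp\Big(\frac14\sum_k|Y_k(x_i)-\tilde Y_k(x_i)|\Big)\lesssim1.
\]
\end{proposition}

\begin{proof}
We couple block by block, in the manner of Berkes and Philipp \cite{BP}. Let $\xi_i$ be the $m$th term of $\tilde Y_k(x_i)$. By \eqref{mom} and \eqref{dens}, up to errors $O(\varepsilon_m/m)$,
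\[
\E^\Q_m\xi_i=\frac1{2m}\sum_{j\sim_ki}\gamma_{jk},\qquad\E^\Q_m\xi_i\bar\xi_j=\frac{\one_{i\sim_kj}}m,\qquad\E^\Q_m\xi_i\xi_j=0,
\]
and $\E_m^\Q|\xi_i|^3\lesssim\varepsilon_m/m$.

Replace the terms one at a time, last first, by independent Gaussians with these means and covariances. For a test function with three bounded derivatives, the total error conditional on $\F_{m_k}$ is $O(\delta_k)$, where
\[
\delta_k=\E^\Q_{m_k}\sum_{m_{k+1}<m\le m_k}\varepsilon_m/m.
\]
Smoothing a Lipschitz function at scale $\delta_k^{1/3}$ shows that the conditional law of $\tilde Y_k$ is within $O(\delta_k^{1/3})$ of the stated shifted Gaussian in the $1$-Wasserstein distance. Realise an optimal coupling using a fresh uniform variable. This can be done measurably \cite[Corollary 5.22]{Villani}. The conditional law of $X_k$ does not depend on the past, which gives the independence.

Let $r_k$ be the size of the coupling error. Both coupled vectors have bounded conditional exponential moments, since the $\xi_i$ are bounded and have mean and variance $O(1/m)$. By Cauchy--Schwarz, the conditional expectation of $\e^{2\lambda r_k}$ is at most $1+C_\lambda\delta_k^{1/6}$. So $\exp\sum(2\lambda r_k-C_\lambda\delta_k^{1/6})$ is a supermartingale, and
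\[
\E^\Q\e^{\lambda\sum r_k}\le\big(\E^\Q\e^{C_\lambda\sum\delta_k^{1/6}}\big)^{1/2}.
\]
The right side is bounded, by \eqref{eps} and \eqref{crit}.

The last assertion follows in the same way from
\[
\E_m^\Q\exp\big(\tfrac12|\log(1-za)|\one_{|a|>1/2}\big)\le1+C\rho_m/m,
\]
which holds because $|1-za|^{-1/2}$ has bounded average over $d_m$.
\end{proof}

Taking $\Q=\PP$ and using H\"older's inequality proves Theorem \ref{thm:tree}.

\section{Extreme values}\label{sec:max}

We prove Theorem \ref{thm:max} by the barrier method that goes back to Bramson \cite{Bramson}. A quantity is called {\em negligible} if it is $O(n^{-K})$ for every $K$.

Let $\mathsf B$ be Brownian motion with variance $\frac12\log2$ per unit time, and let $g_t$ be its density at time $t$. By the reflection principle, for $b\ge1$,
\begin{equation}\label{ballot}
\PP\big(\max_{s\le t}\mathsf B_s\le b,\ \mathsf B_t\ge-b\big)=\int_{-b}^b\big(g_t(y)-g_t(2b-y)\big)\dd y\lesssim\frac{b^3}{(1+t)^{3/2}}.
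\end{equation}
This probability is asymptotic to $c_0b^3t^{-3/2}$, with $c_0>0$, when $b=o(\sqrt t)$.

We interpolate the walks $\sum\re X_k$ by Brownian motions. Outside an event of negligible probability, the interpolation error is at most $(\log n)^{2/3}$. By Proposition \ref{prop:couple}, the coupling error is then at most $(\log n)^2$ for the $Y_k$, and at most any fixed multiple of $\log n$ for the $\tilde Y_k$.

\subsection*{Upper bound}

We use the expansion in principal minors (cf.~\cite{KS,Tanner}),
\[
\Delta_m(x)=\sum_{I\subset(m,N]}(-1)^{|I|}\det S_{II}\prod_{j\in I}z_j(x).
\]
Its terms are orthogonal, and $\E|\det S_{II}|^2=\binom N{|I|}^{-1}$ by the Cauchy--Binet formula. Hence
\begin{equation}\label{second}
\E|\Delta_m|^2=\sum_{r}\binom{N-m}r\Big/\binom Nr\le\sum_{r=0}^N\Big(1-\frac mN\Big)^r.
\end{equation}
The same bound holds for $\E|\Delta_m'|^2$ with an extra factor $4r^2$ in the sum. At $m=m_k$ these bounds are $O(2^k)$ and $O(8^k)$. The inequality $\sup|f|^2\lesssim\int(|f|^2+|ff'|)$ now gives $\E\sup_{[-1,2]}|\Delta_{m_k}|^2\lesssim4^k$. So with probability $1-O(1/n)$,
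\begin{equation}\label{barrier}
\log|\Delta_{m_k}(y)|\le k\log2+\log n\qquad\text{for all }k\le n,
\end{equation}
simultaneously for all $y\in[-1,2]$.

Let $A(y)$ be the event that \eqref{barrier} holds at $y$ and $|\Delta(y)|\ge2^n/n$. Tilt at $y$ with exponent $2$, which gives each generation the drift $\log2$. By stationarity, Proposition \ref{prop:couple} and \eqref{ballot}, we have $\Q(A(y))\lesssim(\log n)^6n^{-3/2}$. Then \eqref{change} and H\"older's inequality give
\[
\E\big[|\Delta(y)|^2;A(y)\big]\le Nn^{-3/2+o(1)}.
\]

The frequencies of $\Delta$ lie in $[0,2N]$. So $\Delta$ equals its convolution with $N\psi(N\cdot)$ for a fixed Schwartz function $\psi$, and $|\Delta(x)|^2\lesssim\int|\Delta(y)|^2N|\psi(N(x-y))|\dd y$. The supremum over $x\in[0,1]$ of the contribution from $y\notin[-1,2]$ has bounded expectation. By Markov's inequality, with probability tending to one,
\[
\max_{[0,1]}|\Delta|^2\lesssim\frac{N^2}{n^2}+N\int_{-1}^2|\Delta(y)|^2\one_{A(y)}\dd y\le N^2n^{-3/2+o(1)}.
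\]

\subsection*{Lower bound}

Fix $\epsilon>0$, and put $k_0=\lfloor\epsilon\log n\rfloor$, $n'=n-2k_0$, $b=k_0/20$ and $\kappa=3\log n/(4n')$. For $0\le t\le n'$ let
\[
V_t(x)=\sum_{k_0\le k<k_0+t}(\re Y_k(x)-\log2),\qquad\Phi(x)=2^{n'}\e^{2V_{n'}(x)}.
\]
Let $A(x)$ now be the event that all of the following hold:
\begin{itemize}
\item $V_t(x)+\kappa t\le b$ for all $t\le n'$, and $V_{n'}(x)+\kappa n'\ge-b$;
\item $|a_m(x)|\le\frac12$ throughout these $n'$ generations;
\item $\log|\Delta_{m_{k_0}}(x)|\ge-k_0$.
\end{itemize}
We apply the second moment method to $Z=\int_0^1\Phi(x)\one_{A(x)}\dd x$. All tilts have exponent $2$, are truncated, and act only in these $n'$ generations, where consequently $Y_k=\tilde Y_k$.

{\em One point.} The third condition has probability $1-o(1)$ by Chebyshev's inequality, and is independent of the later Gaussians. The drift $\kappa$ changes \eqref{ballot} by a Cameron--Martin factor $\exp O(\kappa b+\kappa^2n')=1+o(1)$. By \eqref{eps}, $\|\mathcal E\|_q\lesssim2^{-k_0/4}$, so the event $|\mathcal E|>2^{-k_0/8}$ contributes negligibly to \eqref{change}. The coupling errors are an arbitrarily small fraction of $b$. Hence
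\[
\E Z\sim P_0:=c_0b^3n^{-3/2}.
\]

{\em Distant pairs.} If $|x-y|\ge2^{-k_0/2}$, tilt at both points. The two Gaussian walks are independent from generation $k_0$ onwards, and the bound on $\mathcal E$ still holds. These pairs contribute at most $(1+o(1))P_0^2$ to $\E Z^2$.

{\em Close pairs.} Otherwise let $t$ be the least integer in $[0,n']$ with $|x-y|>2^{-k_0-t}$, or $t=n'$ if there is none. The pairs with a given $t$ have measure $O(2^{-k_0/2-t})$. Tilt at $x$ in all $n'$ generations, and at $y$ in the last $n'-t$ of them. By \eqref{change},
\[
\E[\Phi(x)\Phi(y);A(x)\cap A(y)]=2^t\,\E^\Q[\e^{\mathcal E+2V_t(y)};A(x)\cap A(y)].
\]
The events $\mathcal E>b$ and $V_t(y)<-(\log n)^2$ contribute negligibly to the last expectation. Elsewhere the integrand is at most $\e^{3b-2\kappa t}$.

The Gaussian walks share their first $t$ steps and then separate. This gives three independent pieces, of lengths $t$, $n'-t$ and $n'-t$. Each must satisfy the event in \eqref{ballot} with barrier $O((\log n)^2)$. The close pairs therefore contribute at most a constant times
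\[
2^{-k_0/2}\e^{3b}(\log n)^{18}\sum_{t=0}^{n'}\frac{n^{-3t/(2n')}}{(1+t)^{3/2}(1+n'-t)^3}.
\]
The sum is $O(n^{-3})$: this is immediate for $t\le n'/2$, and for $s=n'-t<n'/2$ we use $n^{s/n'}\le1+2s$. By the choice of $b$, the total is $o(P_0^2)$.

Thus $Z>0$ with probability $1-o(1)$. Pick $x$ uniformly from the set where $A(x)$ holds. This set is $\F_{m_{n-k_0}}$-measurable, so the last $k_0$ generations at $x$ have conditional mean zero and variance $O(k_0)$. With probability $1-o(1)$,
\[
\log|\Delta(x)|\ge n'\log2-\tfrac34\log n-b-2k_0=\log N-\big(\tfrac34+O(\epsilon)\big)\log\log N.
\]
Since $\epsilon$ is arbitrary, Theorem \ref{thm:max} follows.

\section{Orbits at the Heisenberg time}\label{sec:heis}

The last few generations are not Gaussian, and Theorem \ref{thm:gmc} needs their contribution exactly. Let $\mathcal H$ be the group of $M\times M$ permutation matrices with phases, and let $g$ be Haar distributed on $\mathcal H$. Throughout this section $M\to\infty$, and $A_1,A_2\in U(M)$ satisfy
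\begin{equation}\label{flat}
\rho(A_1)\to0,\qquad\rho(A_2)\to0,\qquad\tau:=M^{-1}\Tr A_1A_2^*\to0.
\end{equation}

\begin{proposition}\label{prop:heis}
For $\gamma_1,\gamma_2\ge0$,
\[
\E\prod_{i=1}^2|\det(I-gA_i)|^{\gamma_i}\sim\prod_{i=1}^2c(\gamma_i)M^{\gamma_i^2/4}.
\]
\end{proposition}

We first show that eigenvectors have Gaussian entries. The idea of proving this by counting approximate eigenvectors is due to Backhausz and Szegedy \cite{BS}, who treated adjacency matrices of random regular graphs.

Fix $r=r_1+r_2$. For an $M\times r$ matrix $\varphi$, let $\mathbf A\varphi$ be obtained by applying $A_1$ to the first $r_1$ columns and $A_2$ to the others. Let $\|\varphi\|$ be the Hilbert--Schmidt norm, and $\emp\varphi$ the empirical law of the rows. Let $\mathcal N$ be the set of centred circular Gaussian laws on $\mathbb C^{r_1}\times\mathbb C^{r_2}$, possibly degenerate, whose two components are independent. We use the bounded Lipschitz distance $d$ between laws.

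\begin{lemma}\label{lem:gauss}
Fix $\epsilon>0$. With probability $1-O(\e^{-cM})$, every $\Psi$ with $\|\Psi\|^2\le rM$ and $\|g\mathbf A\Psi-\Psi\|\le1$ satisfies $d(\emp\Psi,\mathcal N)<\epsilon$.
\end{lemma}

\begin{proof}
We use two standard concentration results \cite{Ledoux}. They apply to a function of $M$ independent phases that is $O(M^{-1/2})$-Lipschitz in the Euclidean metric, and to a function of a uniform permutation that changes by $O(1/M)$ under a transposition. In both cases a fixed deviation from the mean has exponentially small probability.

{\em Step 1.} We claim that there are $s_0,c_1>0$ such that, for large $M$ and every $\varphi_0$ with $\|\varphi_0\|^2\le4rM$, the matrix $\varphi=g\varphi_0$ satisfies
\begin{equation}\label{orbit}
\PP\big(d(\emp\varphi,\mathcal N)\ge\epsilon/2,\ {\rm dist}(\mathbf A\varphi,\mathcal H\varphi_0)\le s_0\sqrt M\big)\le\e^{-c_1M}.
\end{equation}
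Otherwise there is a sequence with $s_0\to0$ along which this probability is $\e^{-o(M)}$. We may assume that $\emp\varphi_0$, averaged over multiplication by a phase, converges weakly to a law $\nu$. Let $C$ be the second moment matrix of $\nu$. If $\nu\in\mathcal N$, the first condition in \eqref{orbit} is exponentially unlikely by Hoeffding's inequality. (All our laws have bounded second moments, so finitely many smooth test functions determine $d$ to any given accuracy.) Suppose then that $\nu\notin\mathcal N$.

For $|v|\le1$, let $C^v$ be $C$ with its off-diagonal blocks $C_{12},C_{21}$ multiplied by $v,\bar v$. Let $\mathcal M(C)$ consist of the mixtures of Gaussians with mean $b$ and circular covariance $C^v$, where $\E|b|^2\le4r$ and $|\E v|\le\frac12$.

We have $\nu\notin\mathcal M(C)$. For otherwise $C=\E bb^*+C^{\E v}$. Taking traces gives $b=0$, and then $C_{12}=0$, so $\nu\in\mathcal N$. By compactness of the mixing laws, there is $\delta>0$ with $d(\nu,\mathcal M(C'))\ge\delta$ whenever $\|C'-C\|\le\delta$.

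Split $\varphi_0=\varphi'+\varphi''$ into its rows of norm at most $K$ and the rest. Choose $K$ so that the second moment matrix $C'$ of $\emp\varphi'$ is eventually within $\delta$ of $C$. Condition on the permutation $\pi$ in $g$ and on the phases acting on $\varphi''$. The rows $b_i$ of $\mathbf Ag\varphi''$ are then fixed. Row $i$ of $\mathbf Ag\varphi'$ is a sum of independent circular vectors, and its covariance $C_i$ has blocks
\[
(C_i)_{kl}=\sum_j(A_k)_{ij}\overline{(A_l)_{ij}}\,\big(\varphi'_{\pi(j)}\varphi'^{\,*}_{\pi(j)}\big)_{kl},
\]
where rows are regarded as vectors in $\mathbb C^r$. Replacing this sum by a Gaussian incurs a Lindeberg error whose average over $i$ is $O(K^3\max_k\rho(A_k)^{1/2})\to0$.

The mean of $C_i$ over $\pi$ is $(C')^{v_i}$, where $v_i=(A_1A_2^*)_{ii}$. Its variance, averaged over $i$, is $O(K^4\max_k\rho(A_k))\to0$. A transposition changes $M^{-1}\sum_i\|C_i-(C')^{v_i}\|$ by $O(K^2/M)$. Also, the integral of a Lipschitz function against $\emp\mathbf A\varphi$ is $O(KM^{-1/2})$-Lipschitz in the remaining phases. Finally, the $v_i$ have average $\tau\to0$.

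By the two concentration results, $\emp\mathbf A\varphi$ is within $\delta/2$ of $\mathcal M(C')$, except with exponentially small probability. Averaging over a phase preserves $\mathcal M(C')$ and does not increase $d$. So the phase average of $\emp\mathbf A\varphi$ is at least $\delta/2$ from $\nu$. This excludes the second condition in \eqref{orbit} and proves the claim.

{\em Step 2.} Fix a small $\theta>0$, and then $0<s\le\min(s_0,\theta,\theta\epsilon/2)$. Let $\mathsf v(s)$ be the volume of a ball of radius $s\sqrt M$ in $\mathbb C^{rM}$. Let $\mathcal V$ be the volume of
\[
\big\{\varphi:\ \|\varphi\|^2\le4rM,\ d(\emp\varphi,\mathcal N)\ge\epsilon/2,\ \|g\mathbf A\varphi-\varphi\|\le s\sqrt M\big\}.
\]

Partition the ball $\|\varphi\|^2\le4rM$ into $\e^{o(M)}$ cells, each $\mathcal H$-invariant, such that any two orbits in a cell are within $\theta s\sqrt M$. To do so, round the rows to a fine lattice and use the orbits of the rounded matrices as centres. Rows of norm at most $M^{1/(4r)}$ take $O(\sqrt M)$ values, and there are only $O(M^{1-1/(2r)})$ other rows. So there are $\e^{o(M)}$ centres.

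For $\varphi,\varphi_1$ in the same cell $\mathcal C$,
\[
\PP\big(\|g^{-1}\varphi-\mathbf A\varphi\|\le s\sqrt M\big)\le\PP\big(\|g^{-1}\varphi_1-\mathbf A\varphi\|\le(1+\theta)s\sqrt M\big).
\]
Averaging over $\varphi_1\in\mathcal C$ bounds this by $\mathsf v((1+\theta)s)/{\rm vol}\,\mathcal C$. The left side vanishes unless ${\rm dist}(\mathbf A\varphi,\mathcal H\varphi)\le s\sqrt M$. By \eqref{orbit}, at most a fraction $\e^{-c_1M}$ of each cell contributes to $\E\mathcal V$. Hence
\begin{equation}\label{vol}
\E\mathcal V\le\e^{-c_1M+o(M)}\mathsf v((1+\theta)s).
\end{equation}

{\em Step 3.} As in \eqref{second}, $\E|\det(I-(1-\theta)gA_i)|^2\le M+1$. So both determinants have modulus at most $\e^{\theta M}$, except with exponentially small probability. Assume this, and suppose that some $\Psi$ violates the lemma.

The operator $T=(I-(1-\theta)g\mathbf A)^{-1}$ has norm at most $1/\theta$, and $(I-g\mathbf A)T$ has norm at most $2/(2-\theta)$. So for large $M$, all the points $\Psi+T\zeta$ with $\|\zeta\|\le(1-\theta)s\sqrt M$ are counted in $\mathcal V$. Therefore $\mathcal V\ge\e^{-2r\theta M}\mathsf v((1-\theta)s)$. By \eqref{vol} and Markov's inequality, this has probability at most $\e^{-c_1M+O(r\theta M)}$. Take $\theta$ small.
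\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heis}]
Let $U_i=DPA_iP'$, with $P,P'$ independent uniform permutation matrices. Conjugating both by $P'$ gives a pair distributed as $(gA_1,gA_2)$. Run \eqref{step} from $A_1$ and $A_2$ with the same wiring and phases. Let $\Phi_m=\prod_i|\Delta_m^{(i)}|^{\gamma_i}$, and let $\Q$ be the corresponding untruncated tilt.

The one-step estimates in the proof of Proposition \ref{prop:ric} hold for arbitrary unitary matrices. So Lemma \ref{lem:rec}(ii) applies to $\rho_m^{(1)}$, $\rho_m^{(2)}$ and $\tau_m$, with $w_m=1$ and $R_M=M/t_M$ (or comparison sequence zero if $t_M=0$). By \eqref{flat}, each of the three is $o(1)\,m/M$ plus an error with $L^q$ norm $O(m^{-1/2})$. Then \eqref{norm} and \eqref{crit} give, for fixed $p\ge1$,
\begin{equation}\label{upto}
\E\Phi_p=(M/p)^{(\gamma_1^2+\gamma_2^2)/4}\big(1+O(p^{-1/4})+o(1)\big).
\end{equation}
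They also show that $\tilde\PP=\Phi_0\PP/\E\Phi_0$ has density bounded in $L^2(\Q)$. Its density in $L^2(\PP)$ is at most a power of $M$, so Lemma \ref{lem:gauss} holds under $\tilde\PP$. The measure $\tilde\PP$ is invariant under relabelling the indices $1,\dots,M$.

{\em Step 1: the resolvent.} Under $\tilde\PP$, an arc of length $l$ contains $O(Ml)$ eigenvalues of $U_i$ on average. By symmetry, it is enough to bound the mean spectral measure at the first basis vector. We have $\Phi_0\lesssim\Phi_1$ and $\E\Phi_0\ge\E\Phi_1$, and $\Phi_1$ does not involve $d_1$. The average of the spectral measure over $d_1$ is uniform, because $(U_i^t)_{11}$ is a polynomial in $d_1$ without constant term for $t\ge1$. This proves the bound.

With eigenvectors normalised by $\|\psi\|^2=M$,
\[
G^{(i)}:=(I-U_i)^{-1}=\sum_j\frac{\psi_j\psi_j^*}{M(1-\e^{\ii\vartheta_j})}.
\]
By symmetry and the bound just proved, the terms with $|\vartheta_j|>R/M$ contribute $O(1/R)$ in mean square to any off-diagonal entry. For fixed $R$, the number of remaining terms and their coefficients are tight. Lemma \ref{lem:gauss} applies to the remaining eigenvectors of $U_1$ and $U_2$ together.

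{\em Step 2: invariance.} Fix $m>p$, and let $\mathsf I=\{1,\dots,p\}$ and $\mathsf J=\{p+1,\dots,m\}$. We may regard these indices as sampled at random after $U_1,U_2$ are drawn. Condition on the matrices and on $\mathsf J$. The eigenvector entries at the indices in $\mathsf I$ are then asymptotically $p$ independent samples from a law in $\mathcal N$. Their law is unchanged if a fixed $V\in U(p)$ acts on the sample index, for the eigenvectors of $U_1$ alone or of $U_2$ alone.

Since $G+G^*=I$, we have $\|G_{\mathsf{JJ}}^{-1}\|\le2$. Letting $M\to\infty$ and then $R\to\infty$, we find that the joint law of the two matrices
\[
H^{(i)}=G^{(i)}_{\mathsf{IJ}}\big(G^{(i)}_{\mathsf{JJ}}\big)^{-1}G^{(i)}_{\mathsf{JI}}
\]
is asymptotically invariant under conjugating either one by $V$.

The upper $m\times m$ corner of $G$ is $(I-U^{[m]})^{-1}$. So Schur's formula gives
\[
(I-U_i^{[p]})^{-1}=G^{(i)}_{\mathsf{II}}=H^{(i)}+\big(I-(U_i^{[m]})_{\mathsf{II}}\big)^{-1}.
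\]
The block $(U_i^{[m]})_{\mathsf{II}}$ tends to zero in $\tilde\PP$-probability as $m\to\infty$, uniformly in $M$. For its off-diagonal entries this follows from unitarity and symmetry. Its diagonal entries are distributed like $z_ma_m$, which has mean square $O(1/m)$ under $\Q$. Inversion is uniformly continuous near matrices with $G+G^*=I$. Hence every limit law of $(U_1^{[p]},U_2^{[p]})$ under $\tilde\PP$ is invariant under conjugating either component.

{\em Step 3: identifying the limit.} Let $\nu$ be a subsequential limit law of this pair under $\Phi_p\PP/\E\Phi_p$, and put $f_i(V)=|\det(I-V)|^{\gamma_i}$. Along the subsequence,
\[
\E\Phi_0/\E\Phi_p\to\int f_1(V_1)f_2(V_2)\,\dd\nu,
\]
and the limit law under $\tilde\PP$ is proportional to $f_1f_2\nu$.

Since $\Phi_p$ does not involve $d_1,\dots,d_p$, the law $\nu$ is invariant under left multiplication by $(t,t)$ for every diagonal unitary $t$. In particular $f_1f_2>0$ almost everywhere, so $\nu$ inherits the two conjugation invariances. It is therefore invariant under left multiplication by every $(VtV^*,V'tV'^*)$. These elements generate a group containing $SU(p)\times SU(p)$ and the common scalars.

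Averaging $f_i$ over $SU(p)$ gives a function of $\det V$, with Fourier coefficients $\hat f_i(j)=\int_{U(p)}f_i(V)\det V^{-j}\dd V$. Consequently
\[
\Big|\int f_1f_2\,\dd\nu-\hat f_1(0)\hat f_2(0)\Big|\le\sum_{j\ne0}|\hat f_1(j)\hat f_2(-j)|.
\]
Now $\det V=(-1)^p\e^{2\ii\arg\det(I-V)}$. The formula of Keating and Snaith \cite{KSn} for the joint moments of the modulus and argument, continued analytically in $j$, gives
\[
|\hat f(j)|=\prod_{k=1}^p\Big|\frac{\Gamma(k)\Gamma(k+\gamma)}{\Gamma(k+\frac\gamma2+j)\Gamma(k+\frac\gamma2-j)}\Big|,\qquad\hat f(0)\sim c(\gamma)p^{\gamma^2/4}.
\]
With $u=k+\gamma/2$, the $k$th factor of $|\hat f(j)/\hat f(0)|$ is $\prod_{l=1}^{|j|}|u-l|/(u+l-1)$. This is at most $1-1/u$ when $j\ne0$. The factor with $k=1$ is square summable in $j$, by Parseval's identity for $p=1$. So the sum over $j\ne0$ is $O(p^{-2})\hat f_1(0)\hat f_2(0)$. Combine this with \eqref{upto} and let $p\to\infty$.
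\end{proof}

\section{Moments and multiplicative chaos}\label{sec:gmc}

We now complete the proof of Theorem \ref{thm:gmc}. Proposition \ref{prop:heis} holds along every sequence satisfying \eqref{flat}. Its relative error is therefore uniformly small once $1/M$ and the three quantities in \eqref{flat} are small. All the moments involved are polynomially bounded by \eqref{norm}, so we may discard events whose probability decays faster than every power of $N$.

\subsection*{Moments}

The quantity $\E\langle|\Delta|^\gamma\rangle^2$ involves two independent sets of phases on the same wiring. It is the expectation in Proposition \ref{prop:heis} with $\gamma_1=\gamma_2=\gamma$, $A_1=W$ and $A_2=D'W$, averaged over a uniform diagonal unitary $D'$. By Hoeffding's inequality we may assume $|\tau|\le N^{-1/3}$. Taking $\gamma_2=0$ instead gives the first moment. So $\langle|\Delta|^\gamma\rangle/(c(\gamma)N^{\gamma^2/4})\to1$ in $L^2$, which proves (a).

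\subsection*{Reduction to short orbits}

Let $0<\gamma<2$ and $\mu_k(x)=|\Delta_{m_k}(x)|^\gamma/\E|\Delta_{m_k}|^\gamma$. We show, assuming only \eqref{chaos}, that for bounded $f$,
\begin{equation}\label{short}
\lim_{K\to\infty}\limsup_{N\to\infty}\E\Big|\int_0^1f(\mu_n-\mu_K)\,\dd x\Big|=0.
\end{equation}
We use Berestycki's truncation \cite{Ber}. Choose $\gamma'>\gamma$ with $\theta=\gamma\gamma'/2-\gamma^2/4<1$. Let $B_k(x)$ be the event $|\Delta_{m_k}(x)|\le2^{\gamma'k/2}$. Markov's inequality with the power $\gamma'-\gamma$, together with \eqref{moments}, gives
\begin{equation}\label{thick}
\E[\mu_b(x);B_k(x)^c]\lesssim2^{-(\gamma'-\gamma)^2k/4},\qquad k\le b.
\end{equation}
For fixed $J$, let $\mu_b^J$ be $\mu_b$ multiplied by the indicators of $B_J,\dots,B_b$. By \eqref{thick}, this changes $\mu_b$ by $O(2^{-cJ})$ in $L^1$. It therefore suffices to show that $\int f(\mu_n^J-\mu_K^J)$ tends to zero in $L^2$. Expanding the square produces the terms $\E\mu_b^J(x)\mu_{b'}^J(y)$ with $b,b'\in\{K,n\}$. Fix $t_0\ge J$.

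Suppose first that $2^{-t}<|x-y|\le2^{1-t}$ with $t>t_0$, and by symmetry that $b'\le b$. Bound the first $\min(t,b')$ generations at $y$ using $B_{\min(t,b')}(y)$, and apply \eqref{moments} to the rest. The term is $O(2^{\theta t})$. These pairs contribute $O(2^{-(1-\theta)t_0})$ in total.

Now let $|x-y|>2^{-t_0}$, and allow constants to depend on $t_0$. Then \eqref{thick} holds with an extra factor $\mu_{b'}(y)$. So the indicators with $k>K$ can be dropped at cost $O(2^{-cK})$. Those that remain are $\F_M$-measurable, where $M=m_K$.

Given $\F_M$, the ratios $\Delta/\Delta_M$ at $x$ and $y$ are jointly distributed as $\det(I-gA_i)$, where
\[
A_1=\e^{\ii xL}P\,\Sigma_M(x),\qquad A_2=\e^{\ii yL}P\,\Sigma_M(y).
\]
Here $L$ is restricted to the first $M$ bonds, and $P$ is an independent uniform permutation matrix. The overlap $\tau$ of $A_1,A_2$ is concentrated around its mean over $P$, whose modulus is at most $|\tau_M(x,y)|$. By Proposition \ref{prop:ric} and \eqref{R}, we may thus assume that all three quantities in \eqref{flat} are $O(2^{-K})$.

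Proposition \ref{prop:heis}, applied also to the normalising constants, now gives
\[
\E_M[\mu_b(x)\mu_{b'}(y)]=(1+o(1))\mu_K(x)\mu_K(y)
\]
as $N\to\infty$ and then $K\to\infty$. Since $\E\mu_K(x)\mu_K(y)\lesssim1$, the four terms cancel in this limit. Letting $t_0\to\infty$ and $J\to\infty$ proves \eqref{short}.

\subsection*{The short orbits}

Assume $\rho(W)\to0$ and fix $K$. Consider the martingale $\log\Delta_{m_K}(x)=\sum_{m>m_K}\xi_m(x)$, where $\xi_m=\log(1-z_ma_m)$. We have $\E_m\xi_m(x)\xi_m(y)=0$. By \eqref{mom} and Proposition \ref{prop:ric}, $\sum\E|\xi_m|^3\to0$ and, in probability,
\begin{align*}
\sum_{m>m_K}\E_m\xi_m(x)\overline{\xi_m(y)}&=\sum_{m>m_K}\frac{w_m}{R_m}+o(1)=-\log\frac{R_{m_K}}N+o(1)\\
&\to-\log\big(1-(1-2^{-K})\Lambda(x-y)\big).
\end{align*}
By the martingale central limit theorem, the finite-dimensional distributions of $\log|\Delta_{m_K}|$ converge to those of a Gaussian field $X^K$ with covariance
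\[
\frac12\sum_{t\ge1}\frac{(1-2^{-K})^t}t\re\Lambda(x-y)^t.
\]
All moments of $\mu_K(x)$ are bounded in $N$. So the normalising constants converge, and integrals can be approximated in $L^2$, uniformly in $N$, by averages over finitely many random points. It follows that $\int f\mu_K$ converges in distribution to $\int f\exp(\gamma X^K-\frac12\gamma^2\E(X^K)^2)$.

The covariances increase with $K$ by positive definite kernels, so these Gaussian measures form a martingale. Its limit is the multiplicative chaos in (b) \cite{Kahane,Shamov}. With \eqref{short}, this gives convergence under $\PP$.

Finally, take two independent sets of phases on one wiring. Their increments have zero conditional cross-covariances, so the same argument gives convergence to two independent copies of the chaos. For bounded continuous $F$, the variance over wirings of $\langle F(\int f\mu_n)\rangle$ therefore tends to zero. Together with (a), this proves (b).

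\section{Connections}

Theorem \ref{thm:tree} concerns the complex logarithm, whose imaginary part is $-\pi$ times the fluctuating part of the level counting function. Averaged over energy and wiring, that fluctuation is therefore asymptotically Gaussian with variance $(2\pi^2)^{-1}\log N$, as Aurich, Bolte and Steiner conjectured for chaotic systems \cite{ABS}. The results here do not address local level statistics. For adjacency matrices of random regular graphs, those have recently been determined \cite{HHW,OAI}.

Some assumption like \eqref{chaos} is necessary. When $W=I$ the graph splits into about $\log N$ loops, each contributing a factor of modulus at most $2$, so Theorem \ref{thm:max} fails. Compare \cite{CZ} for permutation matrices. At bounded degree the shortest orbits have amplitudes of order one, much as the small primes do for the zeta function. One should then not expect an exactly Gaussian chaos, although \eqref{short} still shows that the measure is determined by the first generations.

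The random wiring is essential to the proofs, because it makes the entrance and exit of each new bond independent. For a prescribed graph, or a smooth Hamiltonian, the conjectures of \cite{Keating} remain open.

\end{document}
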